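\documentclass[11pt,a4paper]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,algorithm}
\usepackage[noend]{algpseudocode}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\eps}{\varepsilon}
\newcommand{\Eps}{\mathcal{E}}
\newcommand{\R}{\mathbb{R}}

\title{Degree-Bounded Generalized Polymatroids\\ with Additive Error of Optimal Order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The {\sc Bounded Degree g-polymatroid Element Problem with Multiplicities} asks for a cheapest integral point of a g-polymatroid subject to lower and upper bounds on the edges of a hypergraph. B\'erczi, Berger, Mnich and Vincze showed how to attain the cost of the linear programming relaxation while violating each bound by at most $2\Delta-1$, where $\Delta$ is the largest $\ell_1$-norm of the multiplicities of an element.

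We replace the $\ell_1$-norm by the $\ell_2$-norm, up to a constant factor. For unit multiplicities, and in particular for degree-bounded matroid bases, this gives a deterministic polynomial-time algorithm with error $O(\sqrt\Delta)$. That order is optimal unless $\mathsf P=\mathsf{NP}$. We also determine, up to a constant factor, the optimal error relative to the relaxation for every value of the degree bound and every $\Delta\ge2$. For constant degree bounds it is $\Theta(\log\Delta/\log\log\Delta)$. Finally, with unit multiplicities, the error $\Delta-1$ known for one-sided bounds is attainable for two-sided bounds when $\Delta$ is large, but not, relative to the relaxation, when $\Delta=2$.
\end{abstract}

\section{Introduction}

This paper is about rounding points of matroid and polymatroid polyhedra under degree constraints. The best-known instance is the bounded degree spanning tree problem. There, Goemans~\cite{Goemans} found a tree of at most optimal cost that exceeds the degree bounds by at most $2$, and Singh and Lau~\cite{SL} reduced the error to $1$. Kir\'aly, Lau and Singh~\cite{KLS} treated bases of an arbitrary matroid, with bounds on the edges of a hypergraph of maximum degree $\Delta$. Their error is $2\Delta-1$ in general, and $\Delta-1$ if all bounds are on the same side. B\'erczi, Berger, Mnich and Vincze~\cite{BBMV} extended both guarantees to generalized polymatroids (g-polymatroids) with multiplicities, and applied them to the many-visits TSP. Recently, B\'erczi, Liu, Reis and Tarnawski~\cite{BLRT} proved a weighted version for matroids, again with error linear in $\Delta$.

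The known bounds that are sublinear in $\Delta$ depend on the size of the instance. For matroids on $n$ elements, Bansal and Nagarajan~\cite{BN} obtained error $O(\sqrt\Delta\log n)$. Chekuri, Vondr\'ak and Zenklusen~\cite{CVZ} satisfied $m$ upper bounds within a factor of $O(\log m/\log\log m)$. For partition matroids, the Lov\'asz Local Lemma allows $m$ to be replaced by $\Delta$; see Harris and Srinivasan~\cite{HS}.

Without the matroid, the error $2\Delta-1$ is that of the Beck--Fiala theorem~\cite{BF}. Guo, Fang and Lu improved it to $O(\sqrt\Delta)$ by proving the Koml\'os conjecture~\cite{GFL1}, and then gave an algorithm~\cite{GFL2}, which was refined in~\cite{AS,Li}. Ercan~\cite{Ercan} derived such rounding for strongly base-orderable matroids, where two bases can be mixed by independent exchanges. General matroids do not have this property.

\subsection*{Our results}

An instance of the {\sc Bounded Degree g-polymatroid Element Problem with Multiplicities} consists of a g-polymatroid $Q(p,b)\subseteq\R^S$, costs $c\in\mathbb Q^S$, and a hypergraph $(S,\Eps)$. Each $\eps\in\Eps$ has integer bounds $0\le f(\eps)\le g(\eps)$ and a multiplicity vector $m_\eps\in\mathbb Z_{\ge0}^S$ supported on $\eps$. We look for an integral solution of
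\begin{equation}\tag{LP}\label{LP}
\min\{c\cdot x:\ x\in Q(p,b),\ \ f(\eps)\le m_\eps\cdot x\le g(\eps)\ \text{ for all }\eps\in\Eps\}.
\end{equation}
We assume that \eqref{LP} is feasible, and call its optimum the \emph{LP cost}. Put
\[
\Delta=\max_{j\in S}\sum_{\eps\in\Eps}m_\eps(j),\qquad
\Gamma=\max_{j\in S}\Big(\sum_{\eps\in\Eps}m_\eps(j)^2\Big)^{1/2}.
\]
Then $\Gamma\le\Delta$, and $\Gamma=\sqrt\Delta$ for unit multiplicities. All our algorithms are deterministic.

\begin{theorem}\label{thm:main}
An integral $z\in Q(p,b)$ of at most the LP cost with
\[
f(\eps)-300\,\Gamma\le m_\eps\cdot z\le g(\eps)+300\,\Gamma\qquad\text{for all }\eps\in\Eps
\]
can be found in polynomial time.
\end{theorem}

Small degree bounds can be met much more accurately. For positive integers $d$ and $\Delta$, let $\varphi(d,\Delta)$ be the least positive integer $\lambda$ with $\lambda^2(1+\lambda/d)^\lambda\ge\Delta$. Taking logarithms shows that, for $\Delta\ge3$,
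\[
\varphi(d,\Delta)=\begin{cases}
\Theta(\sqrt\Delta)&\text{if }d\ge\Delta,\\
\Theta\big(\sqrt{d\ln(2\Delta/d)}\big)&\text{if }\ln\Delta\le d\le\Delta,\\
\Theta\big(\ln\Delta\,/\ln(2d^{-1}\ln\Delta)\big)&\text{if }d\le\ln\Delta.
\end{cases}
\]

\begin{theorem}\label{thm:range}
Suppose that $Q(p,b)\subseteq\R^S_{\ge0}$ and that the multiplicities are unit. In polynomial time one can find an integral $z\in Q(p,b)$ of at most the LP cost that violates each lower or upper bound of value $d\ge1$ by at most $600\,\varphi(d,\Delta)$, and violates no bound of value $0$.
\end{theorem}

Since $\varphi(d,\Delta)\le d\,\varphi(1,\Delta)$, this gives an $O(\log\Delta/\log\log\Delta)$-approximation for minimizing $\max_\eps|B\cap\eps|$ over the bases $B$ of any matroid. The minimum crossing spanning tree problem is a special case. The next result shows that Theorem~\ref{thm:range} is tight in the whole range of parameters.

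\begin{theorem}\label{thm:lower}
The following hold for partition matroids with unit multiplicities and upper bounds only.
\begin{enumerate}
\item[(a)] For all $d\ge1$ and $\Delta\ge2$ there is an instance of maximum degree at most $\Delta$, with $g\equiv d$ and \eqref{LP} feasible, in which every basis violates some bound by at least $\varphi(d,\Delta)/2000$.
\item[(b)] Unless $\mathsf P=\mathsf{NP}$, there is a constant $\kappa>0$ such that no polynomial-time algorithm achieves error $\kappa\sqrt\Delta$ on all instances that have a feasible basis.
\end{enumerate}
\end{theorem}

The counting argument of~\cite{KLS} does not decide whether the one-sided error $\Delta-1$ can also be achieved for two-sided bounds. The answer depends on $\Delta$ and on the multiplicities.

\begin{theorem}\label{thm:two}
Consider two-sided bounds and integral points of at most the LP cost.
\begin{enumerate}
\item[(a)] With unit multiplicities and $\Delta>90000$, error $\Delta-1$ can be achieved in polynomial time.
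\item[(b)] With unit multiplicities and $\Delta=2$, a point with error $\Delta-1$ need not exist.
\item[(c)] With general multiplicities, error $5\Delta/4-1$ can be unavoidable, for every $\Delta$ divisible by $4$.
\end{enumerate}
\end{theorem}

All our upper bounds come from one rounding theorem. As in the Local Lemma, its hypothesis is checked separately at each element. We write $\{y\}=y-\lfloor y\rfloor$.

\begin{theorem}\label{thm:round}
Let $x^0\in Q(p,b)$, $c\in\R^S$ and $a_1,\dots,a_m\in[-1,1]^S$ be rational. Let $\lambda_i$ and $V_i$ be positive integers with $V_i\ge\sum_ja_{ij}^2\{x^0_j\}(1-\{x^0_j\})$, and suppose that
\begin{equation}\label{eq:local}
\sum_{i=1}^m\frac{a_{ij}^2}{\lambda_i^2}\Big(1+\frac{\lambda_i}{V_i}\Big)^{-\lambda_i}\le1\qquad\text{for all }j\in S.
\end{equation}
Then one can find in polynomial time an integral $z\in Q(p,b)$ with $\lfloor x^0\rfloor\le z\le\lceil x^0\rceil$, $c\cdot z\le c\cdot x^0$, and $|a_i\cdot(z-x^0)|\le300\lambda_i$ for all $i$.
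\end{theorem}

Our algorithm builds on that of Guo, Fang and Lu~\cite{GFL2}. From it we take the plan of keeping the number of endangered rows below a fraction of the number of fractional variables by moves of nonpositive curvature. We also follow it in removing dominant entries and in reserving weight for large rows. Concave row barriers are due to Bansal and Jiang~\cite{BJ} and Guillen and Kobzar~\cite{GK}, and Lemma~\ref{lem:curv} is a variant of a trace argument from~\cite{GK,LRR}. The fact that a matroid leaves half of the dimensions free is used in~\cite{KLS,BN}.

Two ingredients are new. First, we replace the eigenvalue potential of~\cite{GFL2} by an explicit load on each element, controlled through one auxiliary variable per element. Second, we let rows pass through phases whose barriers are powers of Raghavan's pessimistic estimator~\cite{Rag}. This makes the error sensitive to the variance, which is what Theorem~\ref{thm:range} needs. The proof does not use any discrepancy theorem as a black box.

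Sect.~\ref{sec:pre} collects two analytic facts, and Sect.~\ref{sec:poly} the polyhedral ones. Sect.~\ref{sec:round} proves Theorem~\ref{thm:round}, and Sect.~\ref{sec:app} applies it to degree bounds. The lower bounds are in Sect.~\ref{sec:lower}, and Sect.~\ref{sec:disc} lists what remains open.

\section{Preliminaries}\label{sec:pre}

We write $x(Y)=\sum_{j\in Y}x_j$, denote the characteristic vector of $Y$ by $\chi_Y$, and use $\|\cdot\|$ for the Euclidean norm. Set functions are given by value oracles. Running times are measured in bit operations and oracle calls.

For $y\in[0,1]$, $|a|\le1$ and $\theta>0$, the inequalities of Jensen, Hoeffding and Bennett for a Bernoulli variable give
\begin{equation}\label{eq:mgf}
0\le\ln(1-y+ye^{\theta a})-\theta ay\le\min\big\{\theta^2a^2/8,\ (e^\theta-1-\theta)\,a^2y(1-y)\big\}.
\end{equation}
Comparing power series shows that $e^\theta-1-\theta\le\theta(e^\theta-1)/2$.

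\begin{lemma}\label{lem:curv}
Let $F(\xi)=\sum_rw_r\prod_{l=1}^N(1+\alpha_{rl}\xi_l)^{1/8}$ be a finite sum with all $w_r\ge0$. Then $\nabla^2F(0)$ is negative semidefinite on a subspace of $\R^N$ of codimension at most $N/8$.
\end{lemma}

\begin{proof}
Let $A=\sum_rw_r\alpha_r\alpha_r^T$, and let $D$ be its diagonal part. Then $\nabla^2F(0)=(A-8D)/64$. Coordinates with $D_{ll}=0$ give zero rows and can be ignored. On the others, $D^{-1/2}AD^{-1/2}$ is positive semidefinite with trace at most $N$. Hence at most $N/8$ of its eigenvalues exceed $8$.
\end{proof}

\section{Polyhedral background}\label{sec:poly}

Let $p,b:2^S\to\mathbb Z$ vanish on $\emptyset$, with $p$ supermodular and $b$ submodular, and assume that $b(X)-p(Y)\ge b(X-Y)-p(Y-X)$ for all $X,Y\subseteq S$. The g-polymatroid $Q(p,b)$ is the set of all $x\in\R^S$ with $p(Y)\le x(Y)\le b(Y)$ for all $Y\subseteq S$; see~\cite{Frank}. Submodular minimization, and linear optimization over $Q(p,b)$ with explicit extra constraints, take polynomial time~\cite{GLS}.

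We use a standard reduction. Add an element $j_0$ with coordinate $x_{j_0}=-x(S)$, and extend $b$ by $b(Y+j_0)=-p(S-Y)$. The extension is submodular, and $Q(p,b)$ is the projection of its base polyhedron. Give $j_0$ cost zero and coefficient zero in every $a_i$, and translate by $\lfloor x^0\rfloor$. After renaming, it suffices in Theorem~\ref{thm:round} to round $x^0$ to an integral point of
\[
P=\{x\in[0,1]^S:\ x(Y)\le b(Y)\text{ for all }Y\subseteq S,\ x(S)=b(S)\}
\]
that agrees with $x^0$ on its integral coordinates. Here $b$ is integral and submodular, and $b(\emptyset)=0$. Put $n=|S|$.

For $x\in P$, call $j$ \emph{live} if $0<x_j<1$, and let $L$ be the set of live elements. Call $Y$ \emph{tight} if $x(Y)=b(Y)$. The smallest face of $P$ containing $x$ has direction space
\[
U(x)=\{h\in\R^L:\ h(Y\cap L)=0\text{ for all tight }Y\}.
\]
Vectors in $\R^L$ are extended by zeros when needed.

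\begin{lemma}\label{lem:face}
One can compute in polynomial time a partition of $L$ into classes of size at least two such that $U(x)$ consists of the vectors summing to zero on each class. In particular, $\dim U(x)\ge|L|/2$, and the vertices of $P$ are integral.
\end{lemma}

\begin{proof}
Tight sets are closed under union and intersection. Let $T(j)$ be the smallest tight set containing $j$; it can be found by submodular minimization. Group the elements according to $T(j)$. Every tight set is a union of groups. Conversely, if $C$ is the group of $j$, then $T(j)-C$ is the union of the sets $T(j')$ with $j'\in T(j)-C$, so it is tight. Thus $C$ is a difference of nested tight sets. This gives the description of $U(x)$, with the nonempty sets $C\cap L$ as classes. It also shows that $x(C)$ is an integer, so $|C\cap L|\ne1$.
\end{proof}

\section{Rounding under a local condition}\label{sec:round}

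In this section we prove Theorem~\ref{thm:round}. We move $x$ through $P$ in small steps. Each row distributes a charge over its live elements, and its total charge becomes large before its error does. We keep the load of every element small. Then only few rows have a large charge, and we can afford to protect each of them by a linear equation.

\subsection*{Rows and phases}

Discard the rows with $\lambda_i>n$, since they are satisfied automatically. Replace all entries of absolute value below $1/n$ by zero, which changes each error by at most $1$. Add the negative of every row, so that only upper bounds on the errors are needed. We omit the row index when discussing a single row.

For each row, let $t\ge1$ be the largest integer with $3^{t-1}\le\min\{m,(1+\lambda/V)^\lambda\}$, where $m$ still denotes the original number of rows. Then $3^{-t}\le1/m+(1+\lambda/V)^{-\lambda}$, so \eqref{eq:local} gives
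\begin{equation}\label{eq:sum}
\sum_i\frac{a_{ij}^2}{3^{t_i}\lambda_i^2}\le4\qquad\text{for all }j\in S.
\end{equation}
Also $t-1<\lambda^2/V$, and hence $t\le\lambda^2$. Define
\[
M_0=128\cdot3^t\lambda^2,\qquad M_k=\frac{8\lambda^2}{4^{k-1}t},\qquad\theta_k=\frac{2^{k-1}t}{\lambda}\qquad(k\ge1).
\]
For $k\ge0$, put
\[
T_k=\{j:\ 0<a_j^2\le M_k/8\},\qquad\mu_k=\sum_{j\in T_k\cap L}a_j^2.
\]
The sets $T_k$ are nested, and $T_0=T_1$ is the support of $a$. Every row starts in phase $0$. It passes from phase $k$ to phase $k+1$ as soon as $\mu_k<M_k$, possibly several times between two steps. It \emph{retires} on entering a phase with $T_k=\emptyset$, which happens for some $k=O(\log n)$. During a step, a row in phase $k\ge1$ therefore satisfies $M_k\le\mu_k<M_{k-1}$.

\subsection*{Charges and loads}

Besides $x$, we maintain auxiliary variables $v_j>0$ for $j\in S$, initially equal to $1$. A row in phase $0$ \emph{charges} $\ell_j=2a_j^2/M_0$ to each live element $j$. For a row in phase $k\ge1$, let $\bar x$ and $\bar v$ be the values of $x$ and $v$ at the start of the phase, and put
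\[
G(x)=\sum_{l\in T_k}\ln\frac{1-x_l+x_le^{\theta_ka_l}}{1-\bar x_l+\bar x_le^{\theta_ka_l}},\qquad u_l=\frac{v_l}{\bar v_l}.
\]
The function $G$ is concave. The row charges
\begin{equation}\label{eq:charge}
\ell_j=\frac{a_j^2}{2^kM_0}\cdot\frac{e^{G(x)/8}}{u_j}\prod_{l\in T_k\cap L}\Big(1+\frac{8a_l^2u_l}{M_{k-1}}\Big)^{1/8}
\end{equation}
to each $j\in T_k\cap L$, and nothing to other elements. In addition, a row in phase $k\ge0$ holds a \emph{reserve} of $e\,a_j^2/(2^kM_0)$ at each live $j$. Retired rows have no charges or reserves. The \emph{load} $\Lambda_j$ of a live element is $1/(100v_j)$ plus all charges and reserves at $j$.

\begin{lemma}\label{lem:charge}
Charges and loads have the following properties.
\begin{enumerate}
\item[(a)] Initially, every load is less than $0.16$.
\item[(b)] No load increases when an element leaves $L$ or a row changes phase.
\item[(c)] Suppose that a row is in phase $k$ and $\mu_k\ge M_k$. If $k=0$, its total charge is at least $2$. If $k\ge1$ and its total charge is at most $2$, then
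\[
G(x)\le H_k:=8\ln\big(2^{k+1}M_0M_{k-1}/M_k^2\big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:sum}, the initial loads are at most $0.01+4(2+e)/128<0.16$. This proves (a).

When an element leaves $L$, the products in \eqref{eq:charge} lose factors that are at least $1$. When a row enters phase $k$, we have $G=0$ and $u\equiv1$, and the product is at most $\exp(\mu_k/M_{k-1})\le e$. The new charge at $j$ is thus at most $e\,a_j^2/(2^kM_0)$, which is the amount by which the reserve drops. This proves (b).

Part (c) is clear for $k=0$. For $k\ge1$, put $\rho=\mu_k/M_{k-1}$ and $\pi_l=a_l^2/\mu_k$ for $l\in T_k\cap L$. The $\pi_l$ sum to $1$ and are at most $1/8$. Bernoulli's inequality gives $(1+8\pi_l\rho u_l)^{1/8}\ge(1+\rho u_l)^{\pi_l}$. Hence the product in \eqref{eq:charge} is at least $\rho\prod_lu_l^{\pi_l}$. By the AM--GM inequality, $\sum_ja_j^2/u_j\ge\mu_k\prod_lu_l^{-\pi_l}$. The total charge is therefore at least $e^{G/8}M_k^2/(2^kM_0M_{k-1})$, and the claim follows.
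\end{proof}

\subsection*{Choosing a direction}

Before each step we select some \emph{guarded} functions of $x$. For a row in phase $0$ we guard both $a\cdot x$ and $\sigma(x)=\sum_ja_j^2x_j(1-x_j)$. For a row in a later phase, we estimate its total charge to within $1/2$, and guard $G$ if the estimate is at least $3/2$. So $G$ is guarded only if the total charge is at least $1$, and unguarded only if it is at most $2$. All guarded functions are concave. By Lemma~\ref{lem:charge}(c), there are at most $\sum_{j\in L}\Lambda_j$ of them.

A \emph{move} $\xi=(h,\tau)\in\R^L\times\R^L$ replaces $x$ by $x+h$, and $v_j$ by $v_j(1+\tau_j)$ for $j\in L$. We track
\[
\Psi=\sum_{j\in L}n^{100\Lambda_j}\qquad\text{and}\qquad\Pi=\|x\|^2-\sum_{j\in S}\ln v_j.
\]
The first quantity controls the loads, and the second measures progress. Keeping $L$ and the phases fixed, we regard the loads and $\Psi$ as functions of $\xi$, and take derivatives at $\xi=0$. Let $E\xi$ be the vector whose entries are $\nabla\Psi\cdot\xi$, $2x\cdot h-\tau(L)$, and $\nabla F(x)\cdot h$ for all guarded functions $F$.

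\begin{lemma}\label{lem:dir}
If $|L|>16$ and $\Psi\le n^{18}$, then there is a unit vector $\xi\in U(x)\times\R^L$ with $E\xi=0$ and $\xi^T\nabla^2\Psi\,\xi\le0$.
\end{lemma}

\begin{proof}
Let $s=|L|$. Every load is at most $0.18<3/16$, so at most $3s/16$ functions are guarded. We can write
\[
\Lambda_j(\xi)=K_j+\frac{N_j(\xi)}{1+\tau_j},
\]
where the constant $K_j$ collects the reserves and the charges from phase $0$. The function $N_j$ is $1/(100v_j)$ plus, for every row in a phase $k\ge1$ that charges $j$, the term
\begin{equation}\label{eq:term}
\ell_j\prod_{l\in T_k\cap L}(1+\alpha_lh_l)^{1/8}(1+\alpha'_l\tau_l)^{1/8},
\end{equation}
where
\[
\alpha_l=\frac{e^{\theta_ka_l}-1}{1-x_l+x_le^{\theta_ka_l}},\qquad\alpha_l'=\frac{8a_l^2u_l}{M_{k-1}+8a_l^2u_l}.
\]
Put $y_j=n^{100\Lambda_j(0)}$. By Lemma~\ref{lem:curv}, the Hessian of $\sum_jy_jN_j$ is negative semidefinite on a subspace $W\subseteq\R^{2s}$ of codimension at most $s/4$.

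The space $U(x)\times\R^L$ has dimension at least $3s/2$ by Lemma~\ref{lem:face}. In it, impose the $s$ equations $\nabla\Lambda_j\cdot\xi=0$, the equation $2x\cdot h=\tau(L)$, and the equations for the guarded functions. The solution space has dimension at least $5s/16-1>s/4$, so it contains a unit vector $\xi\in W$.

Let primes denote derivatives along $\xi$ at $0$. Differentiating $(1+\tau_j)(\Lambda_j-K_j)=N_j$ twice gives $\Lambda_j''+2\tau_j\Lambda_j'=N_j''$. Since $\Lambda_j'=0$ for all $j$, we obtain $\Psi'=0$ and $\Psi''=100\ln n\sum_jy_jN_j''\le0$.
\end{proof}

For $l\in T_k$ we have $\theta_k|a_l|\le\sqrt t$. Thus the coefficients in \eqref{eq:term} satisfy $|\alpha_l|\le e^{\sqrt t}\le3m$ for every $x\in[0,1]^S$, and $0\le\alpha_l'\le1$. If $\Psi\le n^{18}$, then all charges are below $1$, and a move of sufficiently small inverse-polynomial length changes each of them by a factor of $1\pm1/n$. Consequently there is an integer $B\ge n$, polynomial in $m$ and $n$, with two properties:
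\begin{itemize}
\item whenever $\Psi\le n^{18}$, the first three derivatives of $\Psi$ along unit vectors are at most $B$ in absolute value throughout the ball $\|\xi\|\le1/B$;
\item every function $G$ is $B$-Lipschitz on $[0,1]^S$.
\end{itemize}
We set $\eta=1/(200nB)$ and run Algorithm~\ref{alg}.

\begin{algorithm}[ht]
\caption{Rounding under a local condition}\label{alg}
\begin{algorithmic}[1]
\State Set $x\gets x^0$ and $v\gets\mathbf1$. Put all rows in phase $0$, and perform the phase changes that are due.
\While{$|L|>16$}
\State Select the guarded functions.
\State\label{st:dir} Find a rational $\xi=(h,\tau)\in U(x)\times\R^L$ with
\Statex\hspace{4em}$1/2\le\|\xi\|\le1,\qquad\|E\xi\|\le\eta^2,\qquad\xi^T\nabla^2\Psi\,\xi\le\eta.$
\State If $c\cdot h>0$, replace $\xi$ by $-\xi$.
\State Make the move $\gamma\xi$, where $\gamma\le\eta$ is maximal subject to $x+\gamma h\in P$.
\State Update $L$, and then the phases.
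\EndWhile
\State\textbf{return} a cheapest vertex $z$ of the face $\{y\in P:y_j=x_j\text{ for all }j\notin L\}$.
\end{algorithmic}
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:round}]
We may assume that $n>16$.

\paragraph{Termination.}
Initially $\Psi\le n^{17}$ by Lemma~\ref{lem:charge}(a). As long as $\Psi\le n^{18}$, Lemma~\ref{lem:dir} provides a vector for Step~\ref{st:dir}. By Taylor's theorem, the move increases $\Psi$ by at most $\eta^3+\eta^3/2+B\eta^3/6\le B\eta^3$. The updates after the move do not increase $\Psi$, by Lemma~\ref{lem:charge}(b). Hence $\Psi\le n^{17}+1/2$ during the first $100n/\eta^2$ steps. In particular $1/(100v_j)\le0.18$ for all $j$, so $\Pi\le n+n\ln18<4n$.

Call a step \emph{full} if $\gamma=\eta$, and \emph{short} otherwise. A short step lowers the dimension of the smallest face containing $x$, so there are at most $n$ short steps. Since $y-\ln(1+y)\ge y^2/3$ for $|y|\le1/2$, a step changes $\Pi$ by at least $\gamma^2\|\xi\|^2/3-\eta^3$. This is at least $\eta^2/20$ for a full step and at least $-\eta^3$ for a short one. Initially $\Pi\ge0$, so after $100n/\eta^2$ steps we would have $\Pi>4n$. The algorithm therefore stops earlier.

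\paragraph{Correctness.}
The point $x$ stays in $P$, its integral coordinates never change, and its cost never increases. The output $z$ is integral by Lemma~\ref{lem:face}, and $c\cdot z\le c\cdot x^0$.

Fix a row. Let $x^{(k)}$ be the point at which it enters phase $k$, and let $x^*$ be the point at the end of the loop. Put $x^{(k)}=x^*$ for phases that are never entered. Then
\begin{equation}\label{eq:split}
a\cdot(x^*-x^0)=\sum_{k\ge0}D_k+\sum_{k\ge2}\ \sum_{j\in T_{k-1}-T_k}a_j\big(x_j^*-x_j^{(k)}\big),
\end{equation}
where $D_k=\sum_{j\in T_k}a_j(x_j^{(k+1)}-x_j^{(k)})$.

We first bound the double sum. Let $r_k=\sqrt{M_k/8}$, so that $r_{k+1}=r_k/2$ for $k\ge1$. Only elements that are live at $x^{(k)}$ contribute to the $k$th inner sum. Their entries exceed $r_k$ in absolute value, and their squares add up to less than $M_{k-1}=32r_k^2$. So this inner sum is at most $32r_k$, and it is empty if $r_k\ge1$. The double sum is therefore at most $64$.

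By concavity, a step increases a guarded function by at most $\eta^3$. Over the whole run, such increases add up to at most $100n\eta\le1/2$. Hence $D_0\le1$, and $\sigma(x^{(1)})\le V+1$.

Now let $k\ge1$. At the start of phase $k$ we have $G=0\le H_k$. Before any step in which $G$ is not guarded, $G\le H_k$ by Lemma~\ref{lem:charge}(c), and that step increases $G$ by at most $B\eta\le1/2$. Thus $G\le H_k+1$ throughout the phase. Apply the left inequality of \eqref{eq:mgf} at $x^{(k+1)}$ and the right one at $x^{(k)}$, where integral coordinates contribute nothing. This gives
\begin{equation}\label{eq:phase}
D_k\le\frac{H_k+1}{\theta_k}+\min\Big\{\frac{\theta_kM_{k-1}}8,\ \frac{e^{\theta_k}-1}2\,\sigma(x^{(k)})\Big\}.
\end{equation}

To bound the first term, let $R=M_0/M_1=16t3^t\le48^t$. Then
\[
H_1+1=8\ln(4R^2)+1\le75t,\qquad H_k+1=8\ln(2\cdot8^kR)+1\le(38+17k)t\quad(k\ge2).
\]
So the first terms in \eqref{eq:phase} add up to at most
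\[
75\lambda+\sum_{k\ge2}(38+17k)2^{1-k}\lambda=164\lambda.
\]

For $k\ge2$, the second term is at most $\theta_kM_{k-1}/8=2^{3-k}\lambda$, and these bounds add up to $4\lambda$. For $k=1$ and $t=1$, it is at most $\theta_1M_0/8=48\lambda$. For $k=1$ and $t\ge2$, we have $V<\lambda^2$ and
\[
e^{\theta_1}=e^{1/\lambda}e^{(t-1)/\lambda}\le(1+2/\lambda)(1+\lambda/V)\le1+5\lambda/V.
\]
In that case the second term is at most $5\lambda(V+1)/(2V)\le5\lambda$.

Altogether, \eqref{eq:split} is at most $216\lambda+65$. Passing from $x^*$ to $z$ adds at most $16$, and restoring the entries below $1/n$ adds at most $1$. The error is thus at most $216\lambda+82\le300\lambda$.

\paragraph{Time complexity.}
The number of steps is polynomial. The charges and the entries of $E$ and $\nabla^2\Psi$ are explicit elementary expressions in the current rational data. They are polynomially bounded, and can be evaluated to any inverse-polynomial accuracy in time polynomial in the size of the data.

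To carry out Step~\ref{st:dir}, consider the quadratic form
\[
Z(\xi)=\xi^T\nabla^2\Psi\,\xi+(B+1)\eta^{-4}\|E\xi\|^2
\]
on $U(x)\times\R^L$. Any $\xi$ in this space with $1/2\le\|\xi\|\le1$ and $Z(\xi)\le\eta$ meets the requirements. Compute a rational form $\tilde Z$ within $\eta/4$ of $Z$ in operator norm. By Lemma~\ref{lem:dir}, the form $\tilde Z(\xi)-\eta\|\xi\|^2/2$ takes a negative value, and symmetric Gaussian elimination finds a vector at which it does. This vector satisfies $Z(\xi)\le3\eta\|\xi\|^2/4$. Scale it to length close to $3/4$, and round its entries to multiples of $1/N$. To stay in $U(x)$, determine one coordinate in each class of Lemma~\ref{lem:face} from the others. As $Z$ has polynomial norm, a fixed polynomially large integer $N$ keeps $Z(\xi)\le\eta$.

Full steps now add multiples of $\eta/N$ to $x$. In a short step, $\gamma=(q-x(Y))/h(Y)$ for some integer $q$ and some set $Y$, so the common denominator of $x$ grows by a factor of at most $nN$. There are at most $n$ short steps, so $x$ and $\gamma$ have polynomial size throughout. Each $v_j$ is a product of polynomially many rationals of polynomial size. Finally, $\gamma$ and $z$ are found by linear programming over $P$.
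\end{proof}

\section{Approximating the Bounded Degree g-polymatroid Element Problem}\label{sec:app}

In both proofs below, $x^0$ is an optimal solution of \eqref{LP}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose a rational $\Gamma'>\Gamma$ with $300\Gamma'<\lfloor300\Gamma\rfloor+1$. Apply Theorem~\ref{thm:round} to the rows $m_\eps/\Gamma'$, with $\lambda=1$ and $V=|S|$. Their entries lie in $[0,1]$, and \eqref{eq:local} holds by the definition of $\Gamma$. Each bound is violated by at most $300\Gamma'$. The violation is an integer, so it is at most $300\Gamma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:range}]
For each upper bound $g(\eps)\ge1$, take the row $\chi_\eps$ with $V=g(\eps)$. For each lower bound $f(\eps)\ge1$, take the row $\frac{f(\eps)}{x^0(\eps)}\chi_\eps$ with $V=f(\eps)$. In both cases the entries lie in $[0,1]$ and $a\cdot x^0\le V$. As $x^0\ge0$, the variance condition of Theorem~\ref{thm:round} follows.

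Set $\lambda=\varphi(V,2\Delta)\le2\varphi(V,\Delta)$ for each row. The sum in \eqref{eq:local} has at most $2\Delta$ nonzero terms, each at most $1/(2\Delta)$. Theorem~\ref{thm:round} therefore gives $z$ with
\[
z(\eps)\le g(\eps)+600\varphi(g(\eps),\Delta),\qquad z(\eps)\ge\frac{f(\eps)}{x^0(\eps)}\,z(\eps)\ge f(\eps)-600\varphi(f(\eps),\Delta)
\]
for all positive bounds. A lower bound of $0$ is trivial. If $g(\eps)=0$, then $x^0$ vanishes on $\eps$, and so does $z$.
\end{proof}

\section{Lower Bounds}\label{sec:lower}

All matroids in this section are partition matroids whose bases contain exactly one element of each block.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
(a) We can raise the bound of a hyperedge by one, without affecting violations, by adding a new singleton block to that hyperedge. It therefore suffices to use bounds $d'\le d$. Let $u=\lfloor(\varphi(d,\Delta)-1)/1000\rfloor$. We force a violation of at least $\max\{1,u\}\ge\varphi(d,\Delta)/2000$.

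If $u=0$, take two blocks of size two, and let the four bases be the hyperedges, each with bound $1$. Every degree is $2$, the vector $x\equiv1/2$ is feasible, and every basis violates its own bound.

Let $u\ge1$ and $d'=\min\{d,u^2\}$. The minimality of $\varphi$ and the inequality $(1+2/u)^{4u}\le e^8$ give
\[
\Delta>10^6u^2(1+2u/d)^{4u}\ge175u^2(1+2u/d')^{4u}.
\]
Put $k=2+\lceil2u/d'\rceil$, and take $d'k$ blocks of size $k$. As hyperedges, choose $\Delta$ independent uniformly random bases, each with bound $d'$. Then $x\equiv1/k$ is feasible.

The size $X$ of the intersection of a fixed basis with one hyperedge is binomial with parameters $d'k$ and $1/k$. Its mean and its mode are $d'$, and its variance is at most $u^2$. By Chebyshev's inequality, at most $5u$ values carry probability $3/4$ together, so $\Pr[X=d']\ge1/(7u)$. For $0\le i<2u$,
\[
\frac{\Pr[X=d'+i+1]}{\Pr[X=d'+i]}=\frac{d'-i/(k-1)}{d'+i+1}\ge(1+2u/d')^{-2}.
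\]
Summing over the values $d'+u,\dots,d'+2u-1$ gives
\[
\Pr[X\ge d'+u]\ge\tfrac17(1+2u/d')^{-4u}>25u^2/\Delta.
\]
So a fixed basis has all violations below $u$ with probability less than $e^{-25u^2}$. The logarithm of the number of bases is at most $d'k^2\le(3d'+2u)^2/d'\le25u^2$. A union bound finishes the proof.

(b) Charikar, Newman and Nikolov~\cite{CNN} proved that, for systems of $O(N)$ sets on $N$ points, it is $\mathsf{NP}$-hard to distinguish discrepancy $0$ from discrepancy $\Omega(\sqrt N)$. We may assume that all sets have even size, since otherwise the discrepancy is not $0$. Create a block $\{j,\bar j\}$ for each point $j$. For each set $A$, create the hyperedges $A$ and $\{\bar j:j\in A\}$, both with upper bound $|A|/2$. Bases correspond to two-colorings, and the largest violation of a basis is half the discrepancy of its coloring. As $\Delta=O(N)$, the claim follows.
\end{proof}

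\begin{proof}[Proof of Theorem~\ref{thm:two}]
(a) Here $300\Gamma=300\sqrt\Delta<\Delta$, and violations are integers. So Theorem~\ref{thm:main} applies.

(b) Take the blocks $\{w,\bar w\}$ and $\{s_i,\bar s_i\}$ for $i=0,\dots,8$. The element $\bar s_0$ costs $1$, and all others cost $0$. The hyperedges and their nontrivial bounds are
\[
\begin{array}{ll@{\qquad\qquad}ll}
\eps_1=\{s_0,\bar s_1,w\}&\le1, & \eps_6=\{\bar s_3,\bar s_4,s_5\}&\ge2,\\
\eps_2=\{\bar s_0,s_1,w\}&\ge2, & \eps_7=\{\bar s_3,\bar s_5,s_6\}&\ge2,\\
\eps_3=\{s_0,s_1,\bar s_2\}&\le1, & \eps_8=\{s_2,s_4,s_5,s_6,\bar s_7\}&\le3,\\
\eps_4=\{\bar s_0,\bar s_1,\bar s_2,s_3\}&\ge2, & \eps_9=\{\bar s_5,\bar s_6,\bar s_7,s_8\}&\ge2,\\
\eps_5=\{s_2,s_3,\bar s_4\}&\le1, & \eps_{10}=\{s_4,s_7,s_8\}&\le1.
\end{array}
\]
Every element lies in at most two hyperedges. Let $x(w)=1/2$ and
\[
\big(x(s_0),\dots,x(s_8)\big)=\tfrac1{200}\,(1,101,102,4,106,110,114,32,56),
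\]
with complementary values on the barred elements. The first nine constraints hold with equality, and $x(\eps_{10})=194/200$. So the LP cost is less than $1$.

Suppose that a basis $I$ has at most the LP cost and error at most $1$. Then $s_0\in I$. Moreover, $I$ meets every listed hyperedge with a lower bound, and contains no listed hyperedge with an upper bound. If $\bar s_1\in I$, then $w\notin I$ by $\eps_1$, and $I$ misses $\eps_2$. Hence $s_1\in I$. Now $\eps_3,\dots,\eps_9$ force, in turn, $s_2,\dots,s_8\in I$. Thus $\eps_{10}\subseteq I$, a contradiction.

(c) Take the blocks $\{s,\bar s\}$ and $\{w,\bar w\}$, where only $\bar s$ has a cost, equal to $1$. Impose
\[
\Delta\,x(s)+\tfrac\Delta2\,x(w)\le\tfrac\Delta4+1,\qquad\Delta\,x(\bar s)+\tfrac\Delta2\,x(w)\ge\tfrac{5\Delta}4-1.
\]
The point with $x(s)=1/\Delta$ and $x(w)=1/2$ is feasible and costs less than $1$. So a basis of at most the LP cost contains $s$. If it contains $w$, it violates the first bound by $5\Delta/4-1$. Otherwise it violates the second bound by the same amount.
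\end{proof}

\section{Discussion}\label{sec:disc}

For unit multiplicities, Theorems~\ref{thm:range} and~\ref{thm:lower} determine the additive error of LP-based rounding up to a constant factor, for every degree bound and every $\Delta\ge2$. We have not optimized the constants. The bound $2\Delta-1$ of~\cite{BBMV} remains better than Theorem~\ref{thm:main} when $2\Delta-1<300\Gamma$, and in that case one should run their algorithm instead.

The two-sided error $\Delta-1$ is not settled completely. For unit multiplicities, the range $3\le\Delta\le90000$ remains open. The examples in Theorem~\ref{thm:two} compare with the LP cost, as do the algorithms of~\cite{KLS,BBMV}. They do not exclude an algorithm that exploits the existence of a feasible integral solution and compares only with the integral optimum.

\end{document}
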